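\documentclass[12pt,oneside]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,slashed,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\p{\partial}
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\g{\mathfrak g}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\Zin{Z_{\mathrm{in}}}
\def\Zout{Z_{\mathrm{out}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\allowdisplaybreaks[4]

\title[The Standard Model coupled to gravity]{An inverse problem for the Standard Model coupled to gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that small active measurements near one world line determine a solution of the Einstein--Yang--Mills--Higgs--Dirac equations in the whole causal diamond of that world line. The manifold, the metric, the gauge field, the Higgs field and the spinor fields are all recovered, up to the natural gauge. The spacetime is only assumed to be globally hyperbolic, and the fields satisfy no non-degeneracy condition. The compact connected gauge group and its representations are arbitrary, provided that the theory contains a scalar field.
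\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the classical field equations of the Standard Model coupled to Einstein's equations. An observer, confined to a thin neighbourhood of a world line, disturbs the fields slightly and records what comes back. We show that these records determine both the spacetime and the matter in it, throughout the region that signals can reach and return from.

Kurylev, Lassas and Uhlmann \cite{KLU} discovered that nonlinear interactions of waves can be used to see inside a causal diamond. Since then the two halves of our problem have been studied separately.
\begin{itemize}
\item Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} recover the conformal class of the metric for the Einstein--scalar field equations. They assume that four of the background scalar fields have independent differentials near the observer. In vacuum regions they also recover the conformal factor. See \cite{LUW2} for vacuum spacetimes probed by electromagnetic waves.
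\item Uhlmann and Wang \cite{UW} recover the metric up to isometry, under a microlocal linearization stability hypothesis. Their theorem is stated for spacetimes without conjugate points.
\item Chen, Lassas, Oksanen and Paternain \cite{CLOP1,CLOP2,CLOP3,CLOP4} fix the spacetime to be Minkowski space and recover the matter fields. The last of these papers, which is our starting point, treats the full Standard Model. It requires the representations to be hypercharged, meaning that a central element of the Lie algebra acts invertibly.
\item Oksanen and Zhang \cite{OZ} recover a connection in a cubic wave equation on a known globally hyperbolic spacetime.
\end{itemize}

In Theorem \ref{thm:main} below, spacetime and matter are unknown at the same time, and none of these hypotheses is made. The proof rests on the fact that every field gravitates. A method that recovers the metric of a solution also recovers the metrics of the perturbed solutions created by the observer. Einstein's equations then reveal the stress--energy of each probing wave at every point of the diamond, and the background matter can be read off from it.

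\subsection{The Lagrangian}

\subsubsection{Spinors and representations}
We use the signature $(-,+,+,+)$. Let $\Delta=\Delta_L\oplus\Delta_R$ be the space of Dirac spinors. Clifford multiplication is $X\cdot\psi=X^a\Gamma_a\psi$, with $\Gamma_a\Gamma_b+\Gamma_b\Gamma_a=2g_{ab}$. It is skew for the Dirac form, which pairs $\Delta_L$ with $\Delta_R$.

Let $G$ be a compact connected Lie group, possibly trivial, with an $\Ad$-invariant inner product on its Lie algebra $\g$. Let $\W$ be an orthogonal representation of $G$, and let $\V_L,\V_R$ be unitary ones. Our only assumption on the representations is
\[
\W\neq\{0\}.
\]
The group $H=\mathrm{SL}(2,\mathbb C)\times G$ acts on $\R^{1,3}$, $\g$, $\W$ and
\[
\mathcal S_+=(\Delta_L\otimes\V_L)\oplus(\Delta_R\otimes\V_R),\qquad
\mathcal S_-=(\Delta_R\otimes\V_L)\oplus(\Delta_L\otimes\V_R).
\]
We regard all these spaces as real. The real part $\langle\cdot,\cdot\rangle$ of the Dirac form identifies $\mathcal S_-$ with the dual of $\mathcal S_+$. We write $\mathcal Z$ for the kernel of the action of $H$ on $\R^{1,3}\oplus\g\oplus\W\oplus\mathcal S_+$. It is a central subgroup of $H$.

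\subsubsection{Bundles and fields}
Let $P$ be a principal $H$-bundle over a connected four-manifold $M$. A \emph{configuration} is a smooth quadruple $u=(\mathbf e,A,\Phi,\psi)$. Here $\mathbf e:TM\to P\times_H\R^{1,3}$ is an isomorphism (the coframe), $A$ is a connection on the $G$-bundle $P/\mathrm{SL}(2,\mathbb C)$, and $\Phi,\psi$ are sections of the bundles associated with $\W,\mathcal S_+$.

The coframe defines a time-oriented Lorentzian metric $g$ and a spin structure. The Levi-Civita connection and $A$ together give a connection on $P$, with covariant derivative $\nabla$. We write $F$ for the curvature of $A$, $\Box=\nabla^a\nabla_a$ and $\slashed D=\Gamma^a\nabla_a$. An \emph{isomorphism} of configurations is an isomorphism of principal bundles, covering a diffeomorphism, that carries one to the other.

\subsubsection{The Lagrangian}
Fix a smooth $H$-invariant function $\mathbf V$ on $\W\times\mathcal S_+$. It contains the Higgs potential, the Yukawa couplings, any mass terms and the cosmological constant. With $R$ the scalar curvature, the action is
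\[
\mathscr A(u)=\int\Big(\frac12R+\mathscr L\Big)\,d\vol_g,\qquad
\mathscr L=-\frac14\langle F_{ab},F^{ab}\rangle-\frac12\langle\nabla_a\Phi,\nabla^a\Phi\rangle+\frac12\langle\psi,\slashed D\psi\rangle-\mathbf V.
\]
As in \cite{CLOP4}, spinors are classical commuting fields.

\subsection{The inverse problem}

Let $u$ be a critical point of $\mathscr A$ with globally hyperbolic metric. Let $t:M\to\R$ be a Cauchy temporal function \cite{BS}. Thus $dt$ is timelike and $t$ increases from $-\infty$ to $\infty$ along each inextendible future-directed causal curve. Put
\[
\mho_r=(-1,1)\times\{x\in\R^3:|x|<r\},\qquad\mho=\mho_1 .
\]
A \emph{laboratory} is an embedding of $\overline\mho$ in $M$ such that $t(s,x)=s$ and $\p_s$ is timelike, together with a trivialization of $P$ over it. Its axis is the world line $\mu(s)=(s,0)$, and its causal diamond is
\[
\D=I^+(\mu(-1))\cap I^-(\mu(1)).
\]
After an affine change of $t$, every compact timelike curve is the axis of arbitrarily thin laboratories.

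\begin{definition}
An \emph{experiment} is a configuration $u'$ on $P$, with globally hyperbolic metric $g'$, such that
\begin{enumerate}[label={\arabic*.}]
\item $u'=u$ in $\{t\le-1\}$ and outside a compact set;
\item $u'$ solves the Euler--Lagrange equations in $I^-_{g'}(\mho)\setminus\mho$.
\end{enumerate}
The \emph{data set} of $u$ is $\mathcal D_u(\mho)=\{u'|_{\overline\mho}:u'\text{ is an experiment}\}$.
\end{definition}

In other words, any source that can influence the laboratory lies inside it. The data set consists of fields on the fixed cylinder $\overline\mho$, so data sets from different manifolds can be compared.

\begin{theorem}\label{thm:main}
For $j=1,2$, let $u_j$ be a globally hyperbolic critical point of $\mathscr A$ on $P_j\to M_j$, with a laboratory and its diamond $\D_j$. Suppose that $u_1=u_2$ on $\overline\mho$ and that
\[
\mathcal D_{u_1}(\mho)\cap\mathcal U=\mathcal D_{u_2}(\mho)\cap\mathcal U
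\]
for some open neighbourhood $\mathcal U$ of $u_1|_{\overline\mho}$ in the $C^\infty$ topology. Then:
\begin{enumerate}[label={\rm(\roman*)}]
\item There is an isometry $\Psi:(\D_1,g_1)\to(\D_2,g_2)$ equal to the identity on $\mho\cap\D_1$.
\item Over the sets of an open cover of $\D_1$, the map $\Psi$ lifts to isomorphisms from $u_1$ to $u_2$. These lifts differ on overlaps by locally constant elements of $\mathcal Z$, and one of them is the identity over $\mho\cap\D_1$.
\item If every homomorphism $\pi_1(\D_1)\to\mathcal Z$ is trivial, then $u_1|_{\D_1}$ and $u_2|_{\D_2}$ are isomorphic, by an isomorphism equal to the identity near the axis.
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), the associated vector bundles, their connections and the fields $F,\Phi,\psi$ are always identified globally. The remaining ambiguity cannot be removed: twisting $P$ by a flat $\mathcal Z$-bundle does not change the data set.
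\end{remark}

\begin{remark}
It matters that $\mathcal U$ may be arbitrarily small. Otherwise one could pull $u$ back by a large diffeomorphism and bring a distant region into $\mho$. The proof uses only that experiments which are small on all of one manifold have counterparts on the other. Nothing is assumed about the size of the counterparts outside $\mho$.
\end{remark}

\begin{remark}
Our measurement model follows \cite{CLOP4}. Sources may act in all the equations, and they may remain present until the measurement ends. The latter freedom, which is absent in \cite{UW}, lets us satisfy the conservation laws without any assumption on the background. The theorem of \cite{CLOP4} is not a formal special case of ours, since there the metric does not respond to the sources.
\end{remark}

\subsection{Representations for the Standard Model}
For the Standard Model, $G=\mathrm{SU}(3)\times\mathrm{SU}(2)\times\mathrm U(1)$, $\W=\mathbb C^2$ and $\mathcal Z=\mathbb Z_6$, see \cite{BH}. If the gauge group is taken to be $G/\mathbb Z_6$, then (iii) applies whatever the topology of the diamond.

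The theorem also covers right-handed neutrinos, Majorana masses, and the grand unified groups $\mathrm{SU}(5)$ and $\mathrm{Spin}(10)$. Fields that interact only gravitationally are recovered as well. For trivial $G$ and $\mathcal S_+=\{0\}$, it determines the metric and the fields in the Einstein--scalar field system, for any positive number of scalar fields and any globally hyperbolic background.

\subsection{Structure of the proof}
The first task is to obtain a source-to-solution map.
\begin{itemize}
\item We use the modified harmonic and Lorenz gauges of Kov\'acs and Reall \cite{KR}, see also \cite{DR}. In these gauges, gauge modes and constraint violations travel on two auxiliary cones. We make the cones so narrow that neither can cross the laboratory in the available time. Then every small source produces an experiment, and the data determine the response near the axis.
\item The result is formulated for a class of pairs $(u_1,u_2)$ that is preserved by small perturbations. Everything proved afterwards can therefore be applied again to the perturbed fields.
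\end{itemize}
The inversion then has three steps.
\begin{enumerate}[label={\arabic*.}]
\item Three Higgs waves scatter into a fourth through gravity, with an explicit nonzero amplitude. Following the Gaussian beam strategy of Feizmohammadi, Lassas and Oksanen \cite{FLO}, this gives the conformal class. The scaling of the amplitude gives the conformal factor, as in \cite{LUW1,UW}.
\item Step 1, applied to perturbed fields, determines the linearized curvature along each beam. This yields $\Phi$, $\psi$ and $A$, locally up to gauge.
\item Step 2, applied to perturbed fields, shows that the local gauges fit together.
\end{enumerate}

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the field equations and the standard facts that we use. Section \ref{sec:active} constructs the source-to-solution map, and Section \ref{sec:waves} computes its first and third derivatives on Gaussian beams. Theorem \ref{thm:main} is proved in Section \ref{sec:recovery}.

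\section{Preliminaries}\label{sec:prelim}

We write $X\odot Y=X\otimes Y+Y\otimes X$ and $\bar h=h-\frac12(\tr h)g$. Symbols are formed by the rule $\nabla\mapsto\imath\xi$. For this purpose all real bundles are complexified, and all pairings are extended bilinearly.

\subsection{The Euler--Lagrange equations}
For a perturbation $v=(h,W,\Upsilon,\varphi)$, where $h$ is a small symmetric two-tensor, put
\[
u\oplus v=\big(\mathbf e\circ(1+g^{-1}h)^{1/2},\ A+W,\ \Phi+\Upsilon,\ \psi+\varphi\big).
\]
Its metric is $g+h$. Every configuration near $u$ takes this form after a unique small $\mathrm{SL}(2,\mathbb C)$ gauge transformation.

Let a dot denote the derivative along $u\oplus\epsilon v$ at $\epsilon=0$, and let $\beta_b=\nabla^a\bar h_{ab}$. Up to terms that are algebraic in $(h,W)$,
\begin{align}
\dot{\Ric}_{ab}&=\tfrac12(-\Box h_{ab}+\nabla_a\beta_b+\nabla_b\beta_a),\label{varRic}\\
(\nabla^aF_{ab})^{\displaystyle\cdot}&=\Box W_b-\nabla_b\nabla^aW_a-\beta^aF_{ab}-F^{ac}\nabla_ah_{bc},\label{varYM}\\
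(\Box\Phi)^{\displaystyle\cdot}&=\Box\Upsilon-\beta^a\nabla_a\Phi+(\nabla^aW_a)\Phi,\label{varH}\\
(\nabla_a\psi)^{\displaystyle\cdot}&=\nabla_a\varphi-\tfrac18\nabla_bh_{ca}[\Gamma^b,\Gamma^c]\psi,\label{varspin}\\
(\slashed D\psi)^{\displaystyle\cdot}&=\slashed D\big(\varphi+\tfrac18(\tr h)\psi\big)-\tfrac14\beta\cdot\psi.\label{varD}
\end{align}
For the last two formulas see \cite{BG,BGM}. The Euler--Lagrange equations are
\begin{equation}\label{EL}
\Ric-\tfrac12Rg=S+\mathscr Lg,\qquad\nabla^aF_{ab}=J_b,\qquad\Box\Phi=\mathbf V_\Phi,\qquad\slashed D\psi=\mathbf V_\psi,
\end{equation}
where subscripts on $\mathbf V$ denote derivatives and
\begin{align*}
S_{ab}&=\langle F_{ac},F_b{}^c\rangle+\langle\nabla_a\Phi,\nabla_b\Phi\rangle-\tfrac14\langle\psi,\Gamma_a\nabla_b\psi+\Gamma_b\nabla_a\psi\rangle,\\
\langle J_b,Y\rangle&=\langle Y\Phi,\nabla_b\Phi\rangle-\tfrac12\langle\psi,\Gamma_bY\psi\rangle,\qquad Y\in\g.
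\end{align*}
Following \cite{CLOP4}, we call the four equations the Einstein, Yang--Mills, Higgs and Dirac \emph{channels}. The trace of the first, combined with the last, gives
\begin{equation}\label{trace}
R=\langle\nabla_a\Phi,\nabla^a\Phi\rangle+4\mathbf V-\tfrac32\langle\psi,\mathbf V_\psi\rangle.
\end{equation}

\subsection{The Noether identity}
Let $u$ be any configuration, not necessarily critical. Let $\mathcal P(v)$ be the variational derivative of $v\mapsto\mathscr A(u\oplus v)$, taken with respect to the fibre metrics and the volume of $u$. Transposes refer to the same pairing.

The field $\mathcal P(v)$ is obtained from the residuals of \eqref{EL} at $u\oplus v$ by an invertible linear map that depends algebraically on $h$. At $h=0$ this map multiplies the Einstein residual by $-\frac12$ and fixes the others. In particular, $\mathcal P(v)$ vanishes exactly where $u\oplus v$ solves \eqref{EL}. The linearization $\mathcal P'$ at $v=0$ is formally symmetric.

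A one-form $X$ and a section $Y$ of the adjoint bundle generate an infinitesimal automorphism of $P$. It changes the metric $g'$ and the connection $A'$ of $u\oplus v$ by
\[
\nabla'_aX_b+\nabla'_bX_a\qquad\text{and}\qquad X^aF'_{ab}+\nabla'_bY,
\]
where the index is raised with $g'$. We choose its $\mathrm{SL}(2,\mathbb C)$ part so that the form of the coframe in $u\oplus v$ is preserved. The resulting change of $v$ is $\mathcal K_v(X,Y)$, where $\mathcal K_v$ is a first order operator whose coefficients depend on $v$ and $\nabla v$, the leading ones only on $v$. Invariance of the action gives
\begin{equation}\label{noether}
\mathcal K_v^t\,\mathcal P(v)=0 .
\end{equation}
Differentiating at $v=0$ shows that $\mathcal K_0^t\mathcal P'$ is an operator of order at most one.

\subsection{Hyperbolic systems}
Let $t$ be a Cauchy temporal function for $g$. Consider finitely many Lorentzian metrics whose causal cones in $TM$ are strictly nested, the widest being that of $g$. The product $p(x,\xi)$ of their dual quadratic forms is strictly hyperbolic, of degree $d$ say. We call a linear system \emph{diagonal} if, for some integers $m_i$, its $(i,k)$ entry differs from $p(x,D)\delta_{ik}$ by an operator of order at most $d-1+m_i-m_k$. We use the following classical results of Leray's theory \cite{Le,Di,CB}, in which $B\subset M$ is compact.
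\begin{enumerate}[label={(H\arabic*)}]
\item A diagonal system with a smooth source supported in $J^+(B)$ has a unique smooth solution supported in $J^+(B)$. On $\{t\le t_0\}$, each $C^k$ norm of the solution is bounded by some $C^{k'}$ norm of the source. A solution of the homogeneous system in an open past set vanishes if it vanishes for $t\le-1$.
\item Consider $p(x,v,D)v+E(x,\nabla^{\le d-1}v)=N(x,v,D)f$. Here $p$ is of the above type for small $v$, $E(x,0)=0$, $N$ is a differential operator, and all coefficients are smooth. If $f$ is supported in $B$ and small in $C^\infty$, there is a smooth solution on $\{t\le3\}$ supported in $J^+(B)$. It depends smoothly on $f$ and vanishes for $f=0$.
\end{enumerate}
Uniqueness for nonlinear systems follows by applying (H1) to differences. Smallness of a source always refers to a fixed compact support.

\subsection{Light rays}
We use standard causality theory in globally hyperbolic spacetimes \cite{ON}. The relation $\ll$ is open and $\le$ is closed. If $x\ll y\le z$ or $x\le y\ll z$, then $x\ll z$. The endpoints of a causal curve with a corner are chronologically related; we call this the \emph{shortcut principle}.

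A null geodesic segment is \emph{optimal} if its endpoints are not chronologically related. Short segments are optimal. Distinct points with $x\le y$ and $x\not\ll y$ are joined by an optimal segment. We call a segment \emph{stable} if all null geodesic segments close to it, including slightly longer ones, are optimal. The null cut function is lower semicontinuous \cite[Theorem 9.33]{BEE}. Hence an optimal segment becomes stable when it is shortened at either end.

\section{Active measurement}\label{sec:active}

In this section and the next, $u$ is a configuration for which $t$ is a Cauchy temporal function and $\p_s$ is timelike on $\overline\mho$.

\subsection{A slow gauge}
Choose a future unit timelike vector field $T$ on $M$ that is proportional to $\p_s$ on $\overline\mho$. For distinct \emph{speeds} $\tilde c,\hat c\in(0,\frac12)$, define inverse metrics
\[
\tilde g^{ab}=\tilde c^2g^{ab}-(1-\tilde c^2)T^aT^b,\qquad\hat g^{ab}=\hat c^2g^{ab}-(1-\hat c^2)T^aT^b,
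\]
with quadratic forms $\tilde q(\xi)$ and $\hat q(\xi)$. Their causal cones in $TM$ shrink to the line of $T$ as the speeds tend to zero. Put
\[
\tilde Cv=\big(\tilde g^{ab}(\nabla_ah_{bc}-\tfrac12\nabla_ch_{ab}),\ \tilde g^{ab}\nabla_aW_b\big),
\]
and define $\hat C$ in the same way from $\hat g$. These linear operators depend only on $u$, $T$ and the speeds. The \emph{reduced equation} is
\begin{equation}\label{reduced}
\mathcal R(v):=\mathcal P(v)-\mathcal P(0)-\hat C^t\tilde Cv=f.
\end{equation}
It is quasilinear, of order one in the Dirac channel and order two in the others. We write $\ell_v(\xi)$ for its principal symbol with these orders, and $L=\mathcal P'-\hat C^t\tilde C$ for its linearization at zero. The transpose $L^t$ is obtained by exchanging the two speeds.

Let us compute $\ell_v$. Write $g'=g+h$, $\psi'=\psi+\varphi$, $\sigma=d\vol_{g'}/d\vol_g$ and $q(\xi)=g'^{ab}\xi_a\xi_b$. Let $\imath\tilde C(\xi)$ and $\imath\hat C(\xi)$ be the symbols of $\tilde C$ and $\hat C$. Define $C(\xi)$ by the same formula using $g'^{ab}$, and let $\beta(\xi)$ be its first component. With $K(\xi)(X,Y)=(\xi\odot X,\xi\otimes Y)$, and suppressing $\xi$, we have
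\begin{equation}\label{CK}
CK=q,\qquad\tilde CK=\tilde q,\qquad\hat CK=\hat q.
\end{equation}
Define an invertible map $\mathsf G$ by
\[
\langle\mathsf G(\mathsf h,w),(\mathsf h^*,w^*)\rangle=\sigma\big(\tfrac14\langle\bar{\mathsf h},\mathsf h^*\rangle_{g'}+\langle w,w^*\rangle_{g'}\big),
\]
the bar being taken with $g'$. Then $K^t\mathsf G$ and $C$ have the same kernel. Formulas \eqref{varRic}--\eqref{varD}, applied at $u\oplus v$, give
\begin{equation}\label{symbol}
\ell_v(\xi)(\mathsf h,w,\upsilon,\varsigma)=\Big(-Q(\mathsf h,w),\ -\sigma q\upsilon,\ \imath\sigma\big[\xi\cdot(\varsigma+\Lambda\mathsf h)-\tfrac14(\beta(\xi)\mathsf h)\cdot\psi'\big]\Big),
\end{equation}
where
\[
Q=\mathsf G(q-KC)+\hat C^t\tilde C .
\]
The linear map $\Lambda$ is independent of $\xi$. Indeed, a variation of the coframe of $u\oplus v$ is the sum of a $g'$-symmetric variation and an infinitesimal Lorentz rotation. The rotation is algebraic in $\mathsf h$, and by gauge invariance it can be transferred to the spinor. At $v=0$ we have $\Lambda\mathsf h=\frac18(\tr\mathsf h)\psi$.

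\begin{lemma}\label{lem:symbol}
With $p=q\tilde q\hat q$, the matrix $p\,\ell_v^{-1}$ is a polynomial in $\xi$, depending smoothly on $(x,v)$.
\end{lemma}

\begin{proof}
Put $\tilde\Pi=1-\tilde q^{-1}K\tilde C$ and $\hat\Pi=1-\hat q^{-1}K\hat C$. By \eqref{CK} we have $(q-KC)K=0$, $\tilde C\tilde\Pi=0$ and $K^t\hat\Pi^t=0$. The last identity implies $C\mathsf G^{-1}\hat\Pi^t=0$. It follows that
\begin{equation}\label{Qinv}
Q^{-1}=q^{-1}\tilde\Pi\,\mathsf G^{-1}\hat\Pi^t+(\tilde q\hat q)^{-1}KK^t,
\end{equation}
since $Q$ maps the two terms to $\hat\Pi^t$ and $\hat q^{-1}\hat C^tK^t$. So $pQ^{-1}$ is a polynomial. Moreover
\[
CQ^{-1}=-\tilde q^{-1}\tilde C\mathsf G^{-1}\hat\Pi^t+q(\tilde q\hat q)^{-1}K^t,
\]
so $\tilde q\hat q\,CQ^{-1}$ is a polynomial. If the Dirac component of \eqref{symbol} equals $f_D$, then
\[
\varsigma=-\Lambda\mathsf h+q^{-1}\xi\cdot\big((\imath\sigma)^{-1}f_D+\tfrac14(\beta(\xi)\mathsf h)\cdot\psi'\big).
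\]
Since $\beta(\xi)\mathsf h$ is a component of $C(\mathsf h,w)$, multiplication by $p$ clears all denominators.
\end{proof}

\subsection{The direct problem}
Let $N_v$ be a real differential operator with symbol $p\,\ell_v^{-1}$. It has order five on the Dirac channel and four on the others. Put $N=N_0$. Then $NL$ is diagonal with equal weights $m_i$, and $LN$ is diagonal with $m_i$ the orders of the channels. Hence (H1) holds for $L$, with existence coming from $LN$ and uniqueness from $NL$.

Let $f\in C_0^\infty(\mho)$ be small. The equation $N_v\mathcal R(v)=N_vf$ has the form in (H2), so it has a solution $v^f$ on $\{t\le3\}$. Applying an operator with symbol $\ell_v$ to it gives a homogeneous diagonal system for $\mathcal R(v^f)-f$. Thus $v^f$ solves \eqref{reduced}. It is the only small solution vanishing for $t\le-1$, also in any open past set of its own metric. We put
\[
u^f=u\oplus\chi(t)v^f,
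\]
where $\chi=1$ for $t\le2$ and $\chi=0$ for $t\ge\frac52$. This is a small compactly supported perturbation of $u$. So $t$ is still a Cauchy temporal function for it, and $\p_s$ is still timelike.

\subsection{Source-to-solution map}
From now on the hypotheses of Theorem \ref{thm:main} are in force. We reuse the letters $u_1,u_2$ for the following more general objects.

\begin{definition}
A \emph{matched pair} with radii $0<r<r'<1$ consists of experiments $u_j$ on $M_j$, $j=1,2$, such that
\begin{enumerate}[label={\arabic*.}]
\item $t$ is a Cauchy temporal function for $u_j$, $\p_s$ is timelike on $\overline\mho$, and $u_j|_{\overline\mho}\in\mathcal U$;
\item $u_j$ solves \eqref{EL} in $\{t<1\}\setminus\overline{\mho_r}$;
\item $u_1=u_2$ in $\mho_{r'}$.
\end{enumerate}
\end{definition}

The critical points of Theorem \ref{thm:main} form a matched pair with any radii. For a matched pair, the two reduced operators coincide in $\mho_{r'}$.

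\begin{proposition}\label{prop:sts}
Let $(u_1,u_2)$ be a matched pair with radii $r<r'$, and put $\delta=(r'-r)/5$. For all sufficiently small distinct speeds, and then all small $f\in C_0^\infty(\mho_r)$, the pair $(u_1^f,u_2^f)$ is matched with radii $r+2\delta<r'-2\delta$. In particular,
\[
v_1^f=v_2^f\quad\text{in }\mho_r .
\]
\end{proposition}

\begin{proof}
Take the speeds so small that $|dx|\le\delta\,|ds|$ on the causal vectors of $\tilde g$ and $\hat g$ over $\overline\mho$. In both manifolds define
\begin{align*}
\Zin&=\{(s,x):-1\le s\le1,\ |x|\le r+\delta(s+1)\},\\
\Zout&=\{t<-1\}\cup\{(s,x):-1\le s<1,\ |x|<r'-\delta(s+1)\}.
\end{align*}
Then $\Zin\cap\{t<1\}\subset\Zout$. Both $\Zout$ and $\{t<1\}\setminus\Zin$ are open past sets for $\tilde g$ and $\hat g$.

By \eqref{noether} and \eqref{reduced}, the field $z_j=\tilde Cv_j^f$ satisfies
\[
\mathcal K_v^t\hat C^tz_j=-\mathcal K_v^t(\mathcal P(0)+f),\qquad v=v^f_j .
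\]
By \eqref{CK}, the operator on the left has principal symbol $-\hat q$. So $z_j=0$ in $\{t<1\}\setminus\Zin$, and hence $\mathcal P(v_j^f)=0$ there. Thus $u_j^f$ is an experiment with properties 1 and 2.

It remains to prove property 3. By the hypothesis on the data, there is an experiment $u'$ on $M_2$, with metric $g'$ and connection $A'$, such that $u'=u_1^f$ on $\overline\mho$. It solves \eqref{EL} in the open set $I^-_{g'}(\mho)\setminus\Zin$. We compare $u'$ with $u_2^f$ by a continuity argument in the spirit of \cite{CBG}. We regard $z_1$ as a field on $M_2\cap\{t<1\}$, extending it by zero.

Fix $|x|<r'-2\delta$ and let $\nu(s)=(s,x)$. Using the metric of $u_2^f$, put
\[
\Omega_s=I^-(\nu(s)),\qquad B_s=\overline{\Omega_s}\cap\{t\ge-1\}.
\]
The sets $B_s$ are compact, and $B_s=\bigcap_{s'>s}B_{s'}$. Call $s\in[-1,1)$ \emph{good} if $z_2=z_1$ in $\Omega_s$ and there is a bundle map $\Theta:P_2|_{\Omega_s}\to P_2$, covering a local diffeomorphism $\theta$, such that
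\[
\Theta^*u'=u_2^f,\qquad\Theta=\id\ \text{ over }\Omega_s\cap\Zout .
\]
Such a map preserves coframes and connections, so it is determined by its restriction to $\{t<-1\}$. Hence an increasing limit of good values, if less than $1$, is good. The value $-1$ is good. We shall show that each good $s$ is followed by a good $s'>s$. Then all values are good, and $u_2^f=u'=u_1^f$ along $\nu$, as required.

\emph{Step 1: extension of $\Theta$ past the boundary.} The map $\theta$ preserves timelike curves and is the identity on the part of $\Omega_s$ near $\nu(s)$. So $\theta(\Omega_s)\subset I^-_{g'}(\nu(s))$.

Given $y\in\p\Omega_s$, choose $y_0\ll y$ in a convex neighbourhood of $y$. The timelike geodesic from $y_0$ to $y$, without its endpoint, is mapped into the compact set $J^+_{g'}(\theta(y_0))\cap J^-_{g'}(\nu(s))$. By global hyperbolicity its image is extendible. Thus
\[
\exp'_{\theta(y_0)}\circ\,d\theta\circ\exp_{y_0}^{-1}
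\]
extends $\theta$ smoothly near $y$, and parallel transport along these geodesics extends $\Theta$. These local extensions are the identity for $t\le-1$.

Bundle maps are sections of a fibre bundle, so we can patch the local extensions with a partition of unity and a fibrewise retraction. Now $\Theta$ is defined near $\overline{\Omega_s}$, covers a local diffeomorphism, and is the identity for $t\le-1$.

\emph{Step 2: the location of the sources.} We claim that
\begin{equation}\label{avoid}
\theta(B_s\setminus\Zout)\subset I^-_{g'}(\mho)\setminus\Zin .
\end{equation}
The image lies in $J^-_{g'}(\nu(s))\subset I^-_{g'}(\mho)$. Suppose that $y\in B_s$ and $\theta(y)\in\Zin$. Follow $-\p_s$ from $\theta(y)$ down to $t=-1$, and continue to a past-inextendible timelike curve $\alpha$.

The maximal lift of $\alpha$ through $\theta$, starting at $y$, is past-directed timelike and lies in $\Omega_s$ after its initial point. It has no past endpoint, since $\alpha$ has none. So it enters $\{t<-1\}$, where it coincides with $\alpha$. The set of positive parameters where the two curves coincide is closed. It is also open, because $\alpha$ runs in $\Zout$. Hence $y=\theta(y)$. Since $t(y)<1$, this gives $y\in\Zout$ and proves \eqref{avoid}.

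\emph{Step 3: the gauge equation.} Let $g,A$ be the metric and connection of $u_2$. Consider the equation
\begin{equation}\label{gaugeeq}
\tilde C(\theta^*g'-g,\ \Theta^*A'-A)=z_1
\end{equation}
for the map induced by $\Theta$ on the $G$-bundle. Locally this map is a pair $(\theta,\mathbf U)$, with $\mathbf U$ valued in $G$. The second order terms in the two components of \eqref{gaugeeq} are
\[
g'_{ik}\,\p_c\theta^k\,\tilde g^{ab}\p_a\p_b\theta^i,\qquad
\mathbf U^{-1}\tilde g^{ab}\p_a\p_b\mathbf U+\mathbf U^{-1}A'_i\mathbf U\,\tilde g^{ab}\p_a\p_b\theta^i .
\]
Since $d\theta$ is invertible, \eqref{gaugeeq} is a semilinear wave system for the metric $\tilde g$. Parametrizing maps near $\Theta$ by sections $\zeta$ of $TM_2\oplus\Ad$, we write it as
\[
\tilde g^{ab}\nabla_a\nabla_b\zeta+E(\cdot,\zeta,\nabla\zeta)=\varrho,\qquad E(\cdot,0,0)=0.
\]
As $s$ is good, $\varrho$ vanishes on $\Omega_s$ and for $t\le-1$. In particular it vanishes to infinite order on $B_s$. So there are cutoffs $\chi_n$, equal to one near $B_s$, with $\chi_n\varrho\to0$ in $C_0^\infty$.

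Multiply $E$ by a fixed cutoff equal to one near $B_s$, and replace $\varrho$ by $\chi_n\varrho$ with $n$ large. Then (H2) gives a small solution $\zeta$, which vanishes on $\Omega_s$ and for $t\le-1$. We have thus changed $\Theta$, only in $\{t>-1\}\setminus\overline{\Omega_s}$, so that \eqref{gaugeeq} holds near $B_s$. It therefore holds in $\Omega_{s'}$ for $s'>s$ close to $s$.

The identity also solves \eqref{gaugeeq} in $\Zout$, because $u'=u_2\oplus v_1^f$ in $\mho_{r'}$. By uniqueness in the $\tilde g$-past set $\Omega_{s'}\cap\Zout$, the pair $(\theta,\mathbf U)$ is the identity there. Adjust the $\mathrm{SL}(2,\mathbb C)$ part of $\Theta$ slightly so that $\Theta^*u'=u_2\oplus v$ for some small $v$. Over $\Omega_{s'}\cap\Zout$ this part is $\pm1$, and it is $1$ by continuity along $\p_s$.

\emph{Step 4: conclusion.} We check that $v$ solves \eqref{reduced} in $\Omega_{s'}$. In $\Zout$ this holds because $v=v_1^f$. By \eqref{avoid} and compactness, $u_2\oplus v$ solves \eqref{EL} in $\Omega_{s'}\setminus\Zout$ if $s'$ is close to $s$. Near that set, $\tilde Cv=z_1$, $\mathcal P(0)$ and $f$ all vanish, so \eqref{reduced} holds there too. By uniqueness, $v=v_2^f$ in $\Omega_{s'}$. Hence $s'$ is good.
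\end{proof}

\section{Reading the amplitudes of linearized waves}\label{sec:waves}

\subsection{Linear dynamics}
Let $\gamma$ be the part of a null geodesic in $\{|t|\le2\}$. Let $\xi$ be a nonzero parallel field tangent to it, future or past pointing, identified with a covector. The Gaussian beam construction \cite{Ra,FLO} gives a complex phase $\vartheta$ near $\gamma$ such that $q(d\vartheta)$ vanishes to infinite order on $\gamma$ and
\[
\vartheta|_\gamma=0,\qquad d\vartheta|_\gamma=\xi,\qquad\operatorname{Im}\vartheta\ge c\operatorname{dist}(\cdot,\gamma)^2,\quad c>0.
\]

A family of sections supported near $\gamma$ has \emph{order $k$} if it has an expansion $e^{\imath\lambda\vartheta}\sum_{n\le k}\lambda^na_n$ as $\lambda\to\infty$. We write $[\,\cdot\,]_k=a_k|_\gamma$. Coefficients that vanish to infinite order on $\gamma$ contribute $O(\lambda^{-\infty})$ and are discarded. A \emph{beam} is a family $b=(h,W,\Upsilon,\varphi)$ of order zero with $Lb=0$ in this sense. Its \emph{polarization} is
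\[
[b]_0=(\mathsf h,w,\upsilon,\varsigma)\in\ker\ell_0(\xi).
\]

Choose parallel orthonormal fields $E_1,E_2$ along $\gamma$, orthogonal to $\xi$. The indices $m,n\in\{1,2\}$ denote components along them. Applying $K^t$ to $Q(\mathsf h,w)=0$ shows that $\ker\ell_0(\xi)$ is given by
\[
\tilde C(\xi)(\mathsf h,w)=0,\qquad C(\xi)(\mathsf h,w)=0,\qquad\xi\cdot\big(\varsigma+\tfrac18(\tr\mathsf h)\psi\big)=0.
\]
The second condition says that $\mathsf h(\xi,\cdot)=\frac12(\tr\mathsf h)\xi$ and $w(\xi)=0$. It implies that $(\mathsf h_{mn})$ is trace-free.

A pair $(\mathsf h,w)$ in the kernel is determined by $(\mathsf h_{mn},w_m)$. Indeed, if these components vanish then the pair lies in the range of $K$, on which $\tilde C$ is injective. All trace-free $\mathsf h_{mn}$ and all $w_m$ occur: extend them by zero and apply $\tilde\Pi$.

\begin{lemma}\label{lem:beams}
Every element of $\ker\ell_0(\xi)$ at a point $x\in\gamma$ is the polarization at $x$ of a beam. If two configurations and their reduced operators agree near $x$, the two beams can be chosen to agree near $x$.
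\end{lemma}

\begin{proof}
We take $b=Nb'$ with $LNb'=0$, where $b'$ has order $-5$ in the Dirac channel and $-4$ in the others. The system $LN$ is diagonal, and on $\gamma$ the vector $\p_\xi p=2\tilde q\hat q\,\xi$ is nonzero and tangent to $\gamma$. So, as for a scalar equation, the transversal Taylor coefficients of the amplitudes of $b'$ are found successively from linear ordinary differential equations along $\gamma$. Their values at $x$ are arbitrary.

The polarization at $x$ can therefore be any vector in the range of $N(\xi)$. Differentiating $N(\xi)\ell_0(\xi)=p(\xi)$ in a direction in which $dp\ne0$ shows that this range contains $\ker\ell_0(\xi)$.
\end{proof}

Put $\mathcal T=2\nabla_\xi+\Box\vartheta$ and $\mathsf f_m=F(\xi,E_m)$ along $\gamma$. A superscript $\circ$ denotes the trace-free part of a $2\times2$ matrix.

\begin{proposition}\label{prop:transport}
Every beam satisfies
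\begin{align}
\mathcal T\upsilon&=0,\qquad[\dot R]_1=2\imath\langle\nabla_\xi\Phi,\upsilon\rangle,\label{trH}\\
\mathcal Tw_m&=\textstyle\sum_n\mathsf h_{mn}\mathsf f_n,\label{trYM}\\
\mathcal T\mathsf h_{mn}&=-2\big(\langle w_m,\mathsf f_n\rangle+\langle w_n,\mathsf f_m\rangle\big)^\circ+(\mathsf M\mathsf h)_{mn},\label{trE}
\end{align}
where $\mathsf M$ is a linear map on trace-free matrices that depends only on the values of $\psi,\xi,E_1,E_2$. If $\mathsf h$, $w$ and $\upsilon$ vanish at one point, they vanish along $\gamma$. In that case, with $Y_a=\langle\psi,\Gamma_a\varsigma\rangle$,
\begin{equation}\label{trD}
[\dot\Ric]_1=-\tfrac\imath4\,\xi\odot Y,\qquad\mathcal T\varsigma=\xi\cdot\big(\mathbf V_{\psi\psi}\varsigma-\tfrac18Y\cdot\psi\big).
\end{equation}
The same holds for beams of $L^t$.
\end{proposition}

Equations \eqref{trYM}--\eqref{trE} express the conversion between gauge and gravitational waves in a background field, found by Gertsenshtein \cite{Ge}.

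\begin{proof}
Put $z=\tilde Cb$, so that $\mathcal P'b=\hat C^tz$. Then $\mathcal K_0^t\hat C^tz=\mathcal K_0^t\mathcal P'b$ has order one. As $\hat q(\xi)\ne0$, the family $z$ has order $-1$. So $\mathcal P'b$ has order zero, and it has no Dirac component. Consequently $b$ solves the linearization of \eqref{EL} up to terms of order zero. In the Dirac channel the error is algebraic in $h$.

The coefficient of $\lambda^2$ in $\mathcal P'b$ is $\mathsf GK(d\vartheta)C(d\vartheta)$ applied to the leading amplitude, and $K$ is injective. Hence $\beta$ and $\nabla^aW_a$ have order zero. For any family $a$ of order zero, $\Box a$ has order one and $[\Box a]_1=\imath\mathcal T[a]_0$. Now \eqref{trH} follows from \eqref{varH} and \eqref{trace}.

Contract the Yang--Mills channel with $E_m$. Since $\xi(E_m)=0$, neither $\nabla_b\nabla^aW_a$ nor $\dot J_b$ contributes at order one. The covector $F(\xi,\cdot)$ is orthogonal to $\xi$, and $\mathsf h(\xi,E_m)=0$. So \eqref{varYM} gives \eqref{trYM}.

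By \eqref{varRic},
\begin{equation}\label{Ric1}
[\dot\Ric]_1=\tfrac\imath2\big(-\mathcal T\mathsf h+\xi\odot[\beta]_0\big).
\end{equation}
By the Einstein channel this equals $[\dot S]_1$ plus a multiple of $g$. Take the trace-free part of the components along $E_m,E_n$. Since $[\dot F]_1=\imath\,\xi\wedge w$, the Yang--Mills part of $S$ contributes $\imath(\langle w_m,\mathsf f_n\rangle+\langle w_n,\mathsf f_m\rangle)^\circ$. The Higgs part contributes nothing. By \eqref{varspin}, the spinor part involves the beam only through
\[
\xi\wedge\mathsf h(E_m,\cdot)=\textstyle\sum_n\mathsf h_{mn}\,\xi\wedge E_n .
\]
This proves \eqref{trE}. The equations for $\upsilon$ and for $(\mathsf h_{mn},w_m)$ are closed, linear and homogeneous, which gives the vanishing statement.

Suppose now that $\mathsf h,w,\upsilon$ vanish. Then $[\dot S]_1=-\frac\imath4\xi\odot Y$. A nonzero multiple of $g$ is never of the form $\xi\odot X$. So \eqref{Ric1} gives the first formula in \eqref{trD}, and also $[\beta]_0=-\frac12Y$. By \eqref{varD}, the family $\slashed D(\varphi+\frac18(\tr h)\psi)$ has order zero, with leading term $\mathbf V_{\psi\psi}\varsigma+\frac14[\beta]_0\cdot\psi$ on $\gamma$. Apply $\slashed D$ once more. As $\slashed D^2-\Box$ is an operator of order zero, the second formula follows.
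\end{proof}

We call $b$ a \emph{Higgs beam} if $\mathsf h=0$ and $w=0$ at one point, and hence along $\gamma$.

Beams are generated as follows. Suppose that $\gamma$ passes through $x\in\mho_r$. Let $\chi(t)$ increase from $0$ to $1$ in a short interval just before $t(x)$. Then $f=[L,\chi]b$ is supported in $\mho_r$, after narrowing the support of $b$. By (H1),
\begin{equation}\label{launch}
\p_\epsilon v^{\epsilon f}|_{\epsilon=0}=\chi b+O(\lambda^{-\infty})\quad\text{in }C^\infty(\{t\le1\}).
\end{equation}
Here and below, derivatives in the source are taken at fixed $\lambda$. They are multilinear, which gives them a meaning for complex sources.

\begin{lemma}\label{lem:same}
For a matched pair, two null vectors based in $\mho_r$ are tangent to the same geodesic in $M_1$ if and only if they are so in $M_2$.
\end{lemma}

\begin{proof}
Launch a beam with $\upsilon\ne0$ along the earlier vector, and let $v$ be the solution \eqref{launch}. At the base point of the later vector, $v$ has a nonzero limit exactly when the geodesic passes through that point. In this case the limit of $\lambda^{-1}\nabla v$ gives its direction there. By Proposition \ref{prop:sts}, these limits are the same in both manifolds.
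\end{proof}

\subsection{Three-fold linearization}
Take four distinct null geodesics $\gamma_{(k)}$ through points $x_{(k)}\in\mho_r$, with covectors $\xi_{(k)}$ and phases $\vartheta_{(k)}$, $k=0,1,2,3$. Any two of them meet at finitely many points of $\{|t|\le2\}$, and $q(\xi_{(k)}+\xi_{(l)})\ne0$ at these points. Excluding finitely many values of the speeds, we may assume that $p(\xi_{(k)}+\xi_{(l)})\ne0$ there. For a matched pair we arrange this in both manifolds.

For $k=1,2,3$, let $f_{(k)}=[L,\chi_{(k)}]b_{(k)}$ launch Higgs beams as above. Let $b_{(0)}$ be a Higgs beam for $L^t$. Let $\chi_{(0)}$ decrease from $1$ to $0$ just after $t(x_{(0)})$, and put $f_{(0)}=[L^t,\chi_{(0)}]b_{(0)}$. For $f=\sum_{k=1}^3\epsilon_kf_{(k)}$, write $v_{(k)}$, $v_{(kl)}$, $v_{(123)}$ for the derivatives of $v^f$ in the corresponding parameters at $\epsilon=0$. Define
\[
\mathcal I(\lambda)=\int\langle f_{(0)},v_{(123)}\rangle\,d\vol_g .
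\]
By Proposition \ref{prop:sts}, the two members of a matched pair give the same $\mathcal I(\lambda)$.

\begin{proposition}\label{prop:four}
Consider the four curves $\gamma_{(k)}\cap\operatorname{supp}\chi_{(k)}$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If they have no common point, then $\mathcal I(\lambda)\to0$.
\item Suppose that $y$ is their only common point, that the cutoffs equal one near $y$, and that $\sum_k\xi_{(k)}=0$ at $y$. Put $\vartheta=\sum_k\vartheta_{(k)}$ and $\kappa_k=g^{-1}(\xi_{(0)},\xi_{(k)})$ at $y$. Then
\[
\lim_{\lambda\to\infty}\mathcal I(\lambda)=\mathcal M(\upsilon_{(0)},\upsilon_{(1)},\upsilon_{(2)},\upsilon_{(3)})|_y\int_{T_yM}e^{\frac\imath2\nabla^2\vartheta(X,X)}\,d\vol_g(X),
\]
where the integral is nonzero and, summing over cyclic permutations of $1,2,3$,
\[
\mathcal M=2\sum_{\mathrm{cyc}}\frac{\kappa_2\kappa_3}{\kappa_1}\langle\upsilon_{(0)},\upsilon_{(1)}\rangle\langle\upsilon_{(2)},\upsilon_{(3)}\rangle .
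\]
\end{enumerate}
\end{proposition}

The form $\mathcal M$ is the tree-level amplitude for gravitational scattering of massless scalars \cite{DW}. On four copies of a unit vector it equals $2\kappa_1\kappa_2\kappa_3\sum_{k=1}^3\kappa_k^{-2}\neq0$.

\begin{proof}
We have $Lv_{(kl)}=-\mathcal P''(v_{(k)},v_{(l)})$. The right-hand side has phase $\vartheta_{(k)}+\vartheta_{(l)}$ and is concentrated at $\gamma_{(k)}\cap\gamma_{(l)}$, where $\ell_0(\xi_{(k)}+\xi_{(l)})$ is invertible. It has order one in the Dirac channel and two in the others. Solving algebraically order by order and using (H1), we find that $v_{(kl)}$ has an expansion of order zero with the same phase.

By (H1), $v_{(123)}$ is polynomially bounded in $\lambda$. Integration by parts therefore gives
\begin{gather*}
\mathcal I(\lambda)=\int\langle\chi_{(0)}b_{(0)},Lv_{(123)}\rangle\,d\vol_g+O(\lambda^{-\infty}),\\
Lv_{(123)}=-\mathcal P'''(v_{(1)},v_{(2)},v_{(3)})-\sum_{\mathrm{cyc}}\mathcal P''(v_{(1)},v_{(23)}).
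\end{gather*}
The integrand is $e^{\imath\lambda\vartheta}(\lambda^2a+O(\lambda))$, and it is $O(\lambda^{-\infty})$ away from the common points. This proves (i). In case (ii), $d\vartheta(y)=0$ and $\operatorname{Im}\nabla^2\vartheta(y)>0$. Rescaling by $\lambda^{-1/2}$ about $y$ gives the limit $a(y)$ times the stated Gaussian integral, which is nonzero.

It remains to compute $a(y)$. Only terms of $\mathcal P$ containing two derivatives of $v$ in total contribute, and the Dirac channel has none. Moreover, $\mathsf h$ and $w$ vanish at $y$ for all four beams. So in the Einstein channel of $\mathcal P''(v_{(2)},v_{(3)})$ only the Higgs stress--energy remains, with coefficient of $\lambda^2$ equal to
\[
-\tfrac12\,\overline{\xi_{(2)}\odot\xi_{(3)}}\,\langle\upsilon_{(2)},\upsilon_{(3)}\rangle .
\]
Its contraction with $\zeta=\xi_{(2)}+\xi_{(3)}$ vanishes, and $q(\zeta)=2\kappa_1$. The matrix $Q$ does not mix $\mathsf h$ and $w$. So by \eqref{Qinv} the leading metric amplitude of $v_{(23)}$ at $y$ is
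\[
\mathsf h_{(23)}=-\kappa_1^{-1}\langle\upsilon_{(2)},\upsilon_{(3)}\rangle\,\xi_{(2)}\odot\xi_{(3)}+\zeta\odot X
\]
for some covector $X$.

In the pairing with $b_{(0)}$ only the Higgs channel contributes. Its terms with two derivatives come from $\nabla_a(\sigma g'^{ab}\nabla_b\Upsilon)$, and $\sigma g'^{ab}=g^{ab}-\bar h^{ab}+O(h^2)$. Since $\xi_{(1)}+\zeta=-\xi_{(0)}$,
\[
a(y)=\sum_{\mathrm{cyc}}\bar{\mathsf h}_{(23)}(\xi_{(0)},\xi_{(1)})\,\langle\upsilon_{(0)},\upsilon_{(1)}\rangle .
\]
The term $\zeta\odot X$ drops out because $\zeta=-\xi_{(0)}-\xi_{(1)}$. Finally $\kappa_1+\kappa_2+\kappa_3=0$, and so
\[
\overline{\xi_{(2)}\odot\xi_{(3)}}\,(\xi_{(0)},\xi_{(1)})=\kappa_2^2+\kappa_3^2-\kappa_1^2=-2\kappa_2\kappa_3 .
\]
Thus $a(y)=\mathcal M$.
\end{proof}

\section{Recovery of the critical point}\label{sec:recovery}

Throughout this section, $(u_1,u_2)$ is an arbitrary matched pair with inner radius $r$. The diamonds $\D_j$ are formed with its metrics $g_j$.

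\subsection{The conformal structure}
Proposition \ref{prop:conformal} below is a variant of the reconstruction from three-to-one scattering relations in \cite{FLO}. Since our sources and receivers occupy the same set, there is a short direct proof.

A future null vector $\eta$ based at $x\in\mho_r$ has a forward and a backward \emph{ray} in each $M_j$, namely the parts of its geodesic strictly after and strictly before $x$. For $y\in M_j$, let $\mathcal N_j^-(y)$ be the set of $\eta$ whose forward ray reaches $y$ along an optimal segment. Define $\mathcal N_j^+(y)$ in the same way with backward rays. We call $\eta$ stable if the segment is stable. Any $\eta\in\mathcal N^\pm_j(y)$ becomes stable when shifted slightly along its geodesic towards $y$.

If $y\notin\mu$, $t(y)>-1$ and $y\ll\mu(1)$, then $\mathcal N^+_j(y)$ contains a vector based at $\mu(s_+)$, where $s_+=\inf\{s:y\ll\mu(s)\}$. The time-reversed statement also holds. So both sets $\mathcal N_j^\pm(y)$ are nonempty for $y\in\D_j\setminus\mu$. The shortcut principle gives:
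\begin{equation}\label{unique}
\text{two vectors on different geodesics lie in $\mathcal N_j^-(y)$ for at most one $y$.}
\end{equation}

A \emph{cross} at $y$ consists of stable vectors $\eta_{(0)}\in\mathcal N_j^+(y)$ and $\eta_{(1)},\eta_{(2)},\eta_{(3)}\in\mathcal N_j^-(y)$ whose directions at $y$ are distinct and linearly dependent. Any three distinct null directions are independent, and their span contains a circle of null directions. Hence stable $\eta_{(0)},\eta_{(1)},\eta_{(2)}$ with distinct directions can be completed to a cross, with $\eta_{(3)}$ close to $\eta_{(1)}$. For the same reason, the covectors of a cross can be scaled by nonzero factors so that $\sum_k\xi_{(k)}=0$ at $y$.

The four rays of a cross, even when slightly extended, have only $y$ in common. An earlier common point would contradict the stability of $\eta_{(1)}$, and a later one that of $\eta_{(0)}$. So Proposition \ref{prop:four}(ii) applies to every cross.

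\begin{lemma}\label{lem:meet}
If $\eta_{(0)}\in\mathcal N_1^+(y)$ and $\eta_{(1)},\eta_{(2)}\in\mathcal N_1^-(y)$, then the backward ray of $\eta_{(0)}$ and the forward rays of $\eta_{(1)},\eta_{(2)}$ in $M_2$ have a common point. The same holds with $M_1$ and $M_2$ exchanged.
\end{lemma}

\begin{proof}
Shift the three vectors within $\mho_r$ so that they become stable. It suffices to show that the new rays in $M_2$, with their base points included, have a common point. This is a closed condition, since such points lie in $\{|t|\le1\}$. So we may perturb the segments, keeping $y$ fixed, and assume that their directions at $y$ are distinct.

Complete the vectors to a cross. By Proposition \ref{prop:four}(ii) in $M_1$, there are beams with $\lim\mathcal I(\lambda)\ne0$. The four geodesics are distinct in $M_2$ by Lemma \ref{lem:same}. If their closed rays there had no common point, the same would be true after a slight extension. With the cutoffs chosen accordingly, Proposition \ref{prop:four}(i) in $M_2$ would give $\lim\mathcal I(\lambda)=0$.
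\end{proof}

\begin{lemma}\label{lem:point}
For each $y\in\D_1\setminus\mu$ there is $y'\in\D_2\setminus\mu$ with $\mathcal N_1^-(y)\subset\mathcal N_2^-(y')$.
\end{lemma}

\begin{proof}
Fix $\eta_{(0)}\in\mathcal N_1^+(y)$ based at a point $\mu(s_+)$. Call $\eta\in\mathcal N_1^-(y)$ \emph{transversal} if its geodesic differs from that of $\eta_{(0)}$. By Lemma \ref{lem:same}, the two geodesics then also differ in $M_2$. Shifting and perturbing shows that transversal vectors are dense in $\mathcal N_1^-(y)$.

Let $\eta$ be transversal and based at $x$. Let $y'\in M_2$ be any common point of the rays of $\eta$ and $\eta_{(0)}$. We claim that $\eta\in\mathcal N_2^-(y')$.

Suppose not. Then the ray of $\eta$ in $M_2$ has a last point $c$ outside $I^+(x)$, and $c$ comes strictly before $y'$. Take a short future timelike curve in $\mho_r$ from $x$ to a point $x^*$. It misses $c$, and $x^*\not\le c$. Choose $z'\notin\mu$ on the ray, slightly beyond $c$. Then three optimal segments meet at $z'$.
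\begin{itemize}
\item A small forward shift of $\eta$, fixed in advance, lies in $\mathcal N_2^-(z')$ by stability.
\item We have $x\ll z'$ and $x^*\not\le z'$. So $\mathcal N_2^-(z')$ contains a vector based at a point $x'\neq x$ of the timelike curve.
\item The path from $z'$ through $y'$ to $\mu(s_+)$ has a corner. So $\mathcal N_2^+(z')$ contains a vector based at $\mu(s)$ for some $s<s_+$.
\end{itemize}
Lemma \ref{lem:meet} now gives a point $z$ on the ray of $\eta$ in $M_1$ with
\[
x\ll x'\le z\le\mu(s)\ll\mu(s_+).
\]
The points $y$ and $z$ lie on one geodesic. If $z\le y$ then $x\ll y$, and if $y\le z$ then $y\ll\mu(s_+)$. Both contradict optimality, and the claim follows.

By Lemma \ref{lem:meet}, the rays of $\eta$ and $\eta_{(0)}$ do meet in $M_2$. By the claim and the shortcut principle, they meet at only one point $y'$. By Lemma \ref{lem:meet} again, the ray of every vector in $\mathcal N_1^-(y)$ passes through $y'$. The segment up to $y'$ is optimal for transversal vectors by the claim, and for the others by density and the openness of $\ll$.

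Finally, one of these optimal segments starts on the axis, and $y'\le\mu(s_+)$. Hence $y'\in\D_2\setminus\mu$.
\end{proof}

\begin{proposition}\label{prop:conformal}
There is a conformal diffeomorphism $\Psi:\D_1\to\D_2$ equal to the identity on $\mho_r\cap\D_1$.
\end{proposition}

\begin{proof}
Put $\Psi(y)=y'$ as in Lemma \ref{lem:point}, and $\Psi=\id$ on the axis. By \eqref{unique}, this is well defined, and the same construction from $M_2$ to $M_1$ gives its inverse. Short segments ending at $y\in\mho_r\cap\D_1$ are optimal in both manifolds. So $\Psi(y)=y$ for such $y$, again by \eqref{unique}.

Let $y_0\in\D_1\setminus\mu$. By stability there are $\eta_1(y),\eta_2(y)\in\mathcal N_1^-(y)$, on different geodesics, depending smoothly on $y$ near $y_0$. In $M_2$ we have
\[
\Psi(y)=\exp(s_1(y)\eta_1(y))=\exp(s_2(y)\eta_2(y)).
\]
The parameters $s_k(y)$ are bounded away from zero, because small forward shifts of $\eta_k(y)$ also lie in $\mathcal N_1^-(y)$. They stay in a compact part of the domain of the geodesics, because $t(\Psi(y))<1$.

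Any limit point $y''$ of $\Psi(y)$ as $y\to y_0$ therefore has $\eta_1(y_0),\eta_2(y_0)\in\mathcal N_2^-(y'')$. By \eqref{unique} it equals $\Psi(y_0)$, so the $s_k$ are continuous at $y_0$. The two geodesics have independent tangents at $\Psi(y_0)$. The implicit function theorem, applied to two coordinates of the displayed equation, shows that the $s_k$ are smooth. Hence $\Psi$ is smooth, and by symmetry so is its inverse.

The map $\Psi$ takes the part near $y_0$ of each stable segment into a null geodesic. So $\Psi^*g_2$ vanishes on an open subset of the null cone of $g_1$ at $y_0$. It is therefore a multiple of $g_1$, and the signature makes the factor positive.
\end{proof}

\subsection{The conformal factor}

\begin{proposition}\label{prop:isometry}
The map $\Psi$ is an isometry.
\end{proposition}

\begin{proof}
Identify the diamonds by $\Psi$ and write $g_2=e^{2\omega}g_1$. Then $\omega=0$ on $\mho_r\cap\D_1$. Fix $y\in\D_1\setminus\mu$ and a cross at $y$ in $M_1$ with base points in $\mho_r\cap\D_1$. In either manifold, the common points of its slightly extended rays lie in the diamond, where the null geodesics of the two metrics agree. So Proposition \ref{prop:four}(ii) applies in both manifolds at the same point $y$. The phases have the same Taylor series, since the eikonal equation is conformally invariant.

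Take Higgs beams with $\upsilon_{(k)}(x_{(k)})=\tau_k\in\W$. By \eqref{trH}, in $M_j$ we have $\upsilon_{(k)}=\mathsf a_k^j\,\mathbf P_k^j\tau_k$. Here $\mathbf P_k^j$ is parallel transport, and the nonzero scalar $\mathsf a=\mathsf a^j_k$ solves
\[
\operatorname{div}_{g_j}\big(\mathsf a^2\operatorname{grad}_{g_j}\vartheta_{(k)}\big)=0\ \text{ on }\gamma_{(k)},\qquad\mathsf a(x_{(k)})=1.
\]
In passing from $g_1$ to $g_2$, each of these four scalars is therefore multiplied by $e^{-\omega}$. The form $\mathcal M$ is multiplied by $e^{-2\omega}$ and the Gaussian integral by $e^{4\omega}$. Equality of the two limits gives
\[
\mathcal M(\mathbf P^1_0\tau_0,\dots,\mathbf P^1_3\tau_3)=e^{-2\omega(y)}\mathcal M(\mathbf P^2_0\tau_0,\dots,\mathbf P^2_3\tau_3),
\]
where the $\kappa_k$ are computed with $g_1$ on both sides. Take the maximum over all unit vectors $\tau_k$. Parallel transport is orthogonal and $\mathcal M\ne0$, so $\omega(y)=0$.
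\end{proof}

From now on we identify $(\D_1,g_1)$ and $(\D_2,g_2)$ by $\Psi$, and write $(\D,g)$.

\subsection{The matter fields along a light ray}
We now apply Proposition \ref{prop:isometry} to perturbed fields. An \emph{incoming segment} is a future null geodesic segment $\gamma$ from a point $x\in\mho_r\cap\D$ to a point $y\in\D$. It lies in $\D$.

\begin{lemma}\label{lem:curv}
Launch beams for $u_1$ and $u_2$ along an incoming segment $\gamma$, using the same source. Then $\mathsf h_{mn}$, $[\dot\Ric]_1$ and $[\dot R]_1$ are the same for both beams along $\gamma$.
\end{lemma}

\begin{proof}
Let $f\in C_0^\infty(\mho_r)$ be real. For small $\epsilon$ the pair $(u_1^{\epsilon f},u_2^{\epsilon f})$ is matched, by Proposition \ref{prop:sts}. So there is an isometry $\Psi^\epsilon$ between its diamonds. Its domain contains any given compact subset of $\D$ when $\epsilon$ is small, and it is the identity in $\mho_r$. Isometries commute with exponential maps. Following a chain of convex neighbourhoods from the axis, we see that $\Psi^\epsilon(y)$ is smooth in $(\epsilon,y)$.

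Put $X=\p_\epsilon\Psi^\epsilon|_{\epsilon=0}$, and let $h_j$ be the metric component of $\p_\epsilon v_j^{\epsilon f}|_{\epsilon=0}$. Then $X=0$ on $\mho_r\cap\D$, and
\begin{equation}\label{Lie}
h_1-h_2=\mathcal L_Xg,\qquad\dot\Rm_1-\dot\Rm_2=\mathcal L_X\Rm,
\end{equation}
where $\Rm$ is the Riemann tensor. The analogous identities hold for $\Ric$ and $R$. By linearity, all this extends to complex $f$.

For the source of a beam, \eqref{launch} gives $\mathcal L_Xg=O(1)$ and $\nabla\mathcal L_Xg=O(\lambda)$, locally uniformly. Along any geodesic $\alpha$,
\[
\tfrac d{ds}g(X,\dot\alpha)=\tfrac12(\mathcal L_Xg)(\dot\alpha,\dot\alpha)=O(1).
\]
In a convex neighbourhood, the geodesics from an open subset reach each point in an open set of directions. So the bound $X=O(1)$ propagates from $\mho_r\cap\D$ to every compact subset of $\D$.

The tensor $\nabla^2X$ is a linear combination of components of $\nabla\mathcal L_Xg$ and $\Rm\otimes X$, so it is $O(\lambda)$. By interpolation, $\nabla X=O(\lambda^{1/2})$. Hence the linearized curvature tensors of the two beams differ by $O(\lambda^{1/2})$, and their coefficients of $\lambda$ and $\lambda^2$ on $\gamma$ agree. Finally, if $\xi(V)=1$ then $[\dot\Rm]_2(E_m,V,E_n,V)=\pm\frac12\mathsf h_{mn}$, the sign depending only on conventions.
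\end{proof}

The bundles $P_1$ and $P_2$ are identified at $x$. We trivialize them along $\gamma$ by parallel transport of a common element of this fibre, each with its own connection. The two coframes then agree along $\gamma$, and $\xi$, $E_1$, $E_2$ have constant components. A superscript $j$ indicates a quantity for $u_j$ in this trivialization.

\begin{proposition}\label{prop:ray}
Along every incoming segment, $\Phi^1=\Phi^2$, $\psi^1=\psi^2$ and $\mathsf f^1_m=\mathsf f^2_m$.
\end{proposition}

\begin{proof}
The operator $\mathcal T$ is the same for both configurations, and we may choose the common polarization at $x$ freely.

\emph{The Higgs field.} By \eqref{trH}, $\upsilon^1=\upsilon^2$, and this vector can take any value at a given point of $\gamma$. Lemma \ref{lem:curv} and the formula for $[\dot R]_1$ show that $\Phi^1-\Phi^2$ is constant along $\gamma$. It vanishes at $x$.

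\emph{The spinor field.} Let $\mathcal S_\xi$ be the kernel of Clifford multiplication by $\xi$ on $\mathcal S_+$. We first show that
\begin{equation}\label{span}
\text{the spinors $X\cdot\varsigma$, with $X\in\R^{1,3}$ and $\varsigma\in\mathcal S_\xi$, span $\mathcal S_-$.}
\end{equation}
Suppose that $\phi\in\mathcal S_+$ annihilates them. Since $\xi\cdot\mathcal S_-\subset\mathcal S_\xi$, we get $\xi\cdot X\cdot\phi=0$ for all $X$. Taking $X=E_1$ gives $\xi\cdot\phi=0$. The Clifford relation then gives $g(\xi,X)\phi=0$ for all $X$, so $\phi=0$.

Use beams with initial polarizations $(0,0,0,\varsigma_k)$, where the $\varsigma_k$ form a basis of $\mathcal S_\xi$. By \eqref{trD}, the $\varsigma^j_k$ solve a linear equation, so they remain a basis along $\gamma$. Lemma \ref{lem:curv} and the first formula in \eqref{trD} give $Y^1=Y^2$ for each $k$, that is,
\[
\langle\psi^1-\psi^2,\Gamma_a\varsigma_k^1\rangle=\langle\psi^2,\Gamma_a(\varsigma^2_k-\varsigma^1_k)\rangle .
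\]
By \eqref{span}, $|\psi^1-\psi^2|\lesssim\sum_k|\varsigma_k^1-\varsigma_k^2|$ along $\gamma$. Now subtract the transport equations in \eqref{trD} and use $\Phi^1=\Phi^2$. This gives
\[
\sum_k|\mathcal T(\varsigma^1_k-\varsigma^2_k)|\lesssim\sum_k|\varsigma_k^1-\varsigma_k^2| .
\]
By Gr\"onwall's inequality $\varsigma_k^1=\varsigma_k^2$, and hence $\psi^1=\psi^2$.

\emph{The curvature.} Use beams, indexed by $k$, whose initial values $(\mathsf h_{mn},w_m)$ form a basis. By \eqref{trYM}--\eqref{trE} they remain a basis, so the $w^1_k$ span the complexification of $\g\oplus\g$ at each point. We know that $\mathsf h^1_{mn}=\mathsf h^2_{mn}$ and $\mathsf M^1=\mathsf M^2$. So \eqref{trE} shows that
\[
\big(\langle w_m^j,\mathsf f_n^j\rangle+\langle w_n^j,\mathsf f_m^j\rangle\big)^\circ
\]
is independent of $j$ for each beam. As a linear function of $w$, this expression determines $\mathsf f$: for $w=(w_1,0)$, its first row is $(\langle w_1,\mathsf f_1\rangle,\langle w_1,\mathsf f_2\rangle)$. Hence $|\mathsf f^1-\mathsf f^2|\lesssim\sum_k|w^1_k-w^2_k|$. By \eqref{trYM}, $|\mathcal T(w^1_k-w^2_k)|\lesssim|\mathsf f^1-\mathsf f^2|$. Gr\"onwall's inequality gives $\mathsf f^1=\mathsf f^2$.
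\end{proof}

\subsection{Retrieval of the gauge}
For an incoming segment $\gamma$ ending at $y$, let $\mathbf P^j_\gamma$ be parallel transport in $P_j$, and put
\[
\mathbf U_\gamma=\mathbf P^2_\gamma\circ(\mathbf P^1_\gamma)^{-1}:(P_1)_y\to(P_2)_y .
\]
By Proposition \ref{prop:ray}, it carries $(\mathbf e_1,\Phi_1,\psi_1)$ to $(\mathbf e_2,\Phi_2,\psi_2)$ at $y$.

\begin{lemma}\label{lem:local}
For incoming segments $\gamma'$ close to $\gamma$, the map $\mathbf U_{\gamma'}$ depends only on the endpoint of $\gamma'$. The resulting bundle map is an isomorphism from $u_1$ to $u_2$ near $y$.
\end{lemma}

\begin{proof}
Consider a family $\gamma_\tau:[0,1]\to\D$ of incoming segments with a fixed endpoint, and let $V=\p_\tau\gamma_\tau$. All the $\gamma_\tau$ are null, so $g(V,\dot\gamma_\tau)$ is constant along each of them. It vanishes at the endpoint, and hence everywhere.

Choose a parallel section of $P_1=P_2$ along the curve of initial points. Transport it along $\gamma_\tau$ to an element $\pi_j(\tau)$ of the fibre of $P_j$ at the endpoint. By the standard formula for the variation of parallel transport, $\pi_j^{-1}\p_\tau\pi_j$ is, up to sign, the integral along $\gamma_\tau$ of the curvature of $P_j$ evaluated on $(\dot\gamma_\tau,V)$, in the parallel trivialization.

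The spin part of this curvature is independent of $j$. So is the $\g$ part, by Proposition \ref{prop:ray} and because $V\perp\dot\gamma_\tau$. Hence $\mathbf U_{\gamma_\tau}$ is independent of $\tau$.

We obtain a smooth bundle map $\mathbf U$ near $y$. By construction it commutes with parallel transport along all incoming segments close to $\gamma$. Their directions span each tangent space. So, as in \cite{CLOP1}, $\mathbf U$ carries one connection to the other.
\end{proof}

Gravitational lensing may produce several separate families of incoming segments through one point. The corresponding isomorphisms differ by a local symmetry of $u_1$. We show that this symmetry is trivial by perturbing once more.

\begin{lemma}\label{lem:glue}
If two incoming segments $\gamma,\gamma'$ end at $y$, then $\mathbf K=\mathbf U_{\gamma'}^{-1}\mathbf U_\gamma$ belongs to $\mathcal Z$.
\end{lemma}

\begin{proof}
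Trivialize $(P_1)_y$. As $\mathbf K$ fixes the coframe, it lies in $\{\pm1\}\times G$.

For real $f\in C_0^\infty(\mho_r)$, deform $\gamma$ and $\gamma'$ smoothly into incoming segments for $u_1^{\epsilon f}$ that still end at $y$. Apply Lemma \ref{lem:local} to the matched pair $(u_1^{\epsilon f},u_2^{\epsilon f})$. We get a local automorphism of $u_1^{\epsilon f}$ covering the identity. Its value $\mathbf K^\epsilon\in\{\pm1\}\times G$ at $y$ is a composition of parallel transports, so it is smooth in $\epsilon$. It fixes the tensors
\[
\mathsf J_n=(\nabla^{n-1}F,\ \nabla^n\Phi,\ \nabla^n\psi)(y),\qquad n\ge1,
\]
of $u_1^{\epsilon f}$. Differentiating at $\epsilon=0$, we find $Y\in\g$, independent of $n$, such that
\begin{equation}\label{sym}
(\mathbf K^{-1}-1)\dot{\mathsf J}_n=Y\mathsf J_n\qquad\text{for all }n.
\end{equation}
By linearity the same holds for complex $f$, with $Y$ in the complexification of $\g$.

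The annihilators of $(\mathsf J_1,\dots,\mathsf J_n)$ in $\g$ form a decreasing sequence of subspaces. So there is an $n$ such that
\[
|Y\mathsf J_{n+1}|\lesssim\sum_{k\le n}|Y\mathsf J_k|\qquad\text{for all }Y.
\]
Let $f$ launch a beam for $u_1$ along $\gamma$ with $\mathsf h(y)=0$. Then
\[
\dot{\mathsf J}_k=(\imath\lambda)^k\big(\xi^{\otimes(k-1)}\otimes(\xi\wedge w),\ \xi^{\otimes k}\otimes\upsilon,\ \xi^{\otimes k}\otimes\varsigma\big)+O(\lambda^{k-1}).
\]
By \eqref{sym} and the choice of $n$, we have $(\mathbf K^{-1}-1)\dot{\mathsf J}_{n+1}=O(\lambda^n)$. So $\mathbf K$ fixes $w_m$, $\upsilon$ and $\varsigma$ at $y$. By Lemma \ref{lem:beams}, these are arbitrary elements of $\g$, $\W$ and $\mathcal S_\xi$.

Finally, $\mathbf K$ commutes with Clifford multiplication. By \eqref{span} it acts trivially on $\mathcal S_-$, and hence on $\mathcal S_+$. Thus $\mathbf K\in\mathcal Z$.
\end{proof}

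\begin{proof}[Proof of Theorem \ref{thm:main}]
The two critical points form a matched pair for every $r<1$. Propositions \ref{prop:conformal} and \ref{prop:isometry} give an isometry $\Psi$. It is independent of $r$, because an isometry of a connected manifold is determined by its restriction to an open set. This proves (i).

Every point of $\D$ is the endpoint of an incoming segment, so Lemma \ref{lem:local} gives local isomorphisms covering $\Psi$. Over $\mho\cap\D$, short segments give the identity. By Lemma \ref{lem:glue}, any two of these isomorphisms differ by a function with values in $\mathcal Z$. This function is locally constant, since $\mathcal Z$ is central and both isomorphisms preserve the connections. This proves (ii).

The transition functions define a flat $\mathcal Z$-bundle over $\D$. Under the hypothesis of (iii) its monodromy is trivial. After multiplication by locally constant elements of $\mathcal Z$, the local isomorphisms then agree on overlaps. One more multiplication by a constant makes the global isomorphism the identity near the axis.
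\end{proof}

\end{document}
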